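# Simple Monodromy of Abelian Varieties in Characteristic $p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be a finitely generated field of characteristic $p$. We prove three theorems on Tate modules of abelian varieties over $K$. First, a tensor product of irreducible constituents of Tate modules lies in a Tate module, up to a constant twist, if and only if its slopes fit into an interval of length one at every $p$-adic place. Second, a similar condition is sufficient for exterior powers. Third, we determine which irreducible representations occur in abelian varieties whose monodromy Lie algebra is simple, except for four representations of exceptional algebras. The criterion is an explicit inequality on the highest weight and does not depend on $p$. In particular $E_6$, $E_7$ and $E_8$ occur in every characteristic $p>0$.

**Résumé.** En caractéristique $p$, nous construisons des produits tensoriels et des puissances extérieures de variétés abéliennes sous des conditions portant sur les pentes. Nous en déduisons, à quatre cas près, la liste des représentations irréductibles qui apparaissent lorsque l'algèbre de Lie de monodromie est simple.

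## 0. Introduction

We begin by fixing the meaning of monodromy. Let $A$ be an abelian variety over a field of characteristic $p$, and let $\ell\neq p$. Then $A$ is defined over a field which is finitely generated over $\overline{\mathbb F}_p$. The Galois group of that field acts on $H^1(A)$, the first cohomology group with coefficients in $\overline{\mathbb Q}_\ell$. The Lie algebra $\mathfrak m(A)$ of the Zariski closure of the image does not depend on the field. It is semisimple [De2, 1.3.9, 3.4.1], and we call it the *monodromy* of $A$.

Let $\mathfrak g$ be a simple Lie algebra over $\overline{\mathbb Q}_\ell$, and let $V_\lambda$ be its irreducible representation of highest weight $\lambda\ne0$. We say that $(\mathfrak g,V_\lambda)$ *occurs in characteristic $p$* if there are an abelian variety $A$ and an isomorphism $\mathfrak g\cong\mathfrak m(A)$ for which $V_\lambda$ is a constituent of $H^1(A)$.

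**Question 0.1.** *Which pairs $(\mathfrak g,V_\lambda)$ occur in characteristic $p$?*

This is the case of simple monodromy of a question of Pink, recorded in [Bü1]. He asked for criteria for a group and a representation to arise from an abelian scheme in characteristic $p$.

In characteristic zero, the work of Satake [Sa] and Deligne [De1] shows that $\mathfrak g$ is classical and $\lambda$ is minuscule. This fails in characteristic $p$. Katz found exponential sums with monodromy $G_2$ [Ka2, Ch. 9]. Bültel [Bü1] showed that every semisimple group, with any faithful representation, is a *quotient* of the monodromy group of an abelian scheme, and he gave further examples in [Bü2] and [Bü3]. The theorem of [Bü1] prescribes the monodromy on part of the cohomology, cut out by a large CM field, and the rest may contribute more simple factors. If such factors are forbidden, only finitely many $\lambda$ survive for each $\mathfrak g$.

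Write $\lambda=\sum a_i\omega_i$ in the numbering of [Bo]. In types $B,C,D$, write also $\lambda=(\lambda_1,\dots,\lambda_n)$ in the usual coordinates, and let $m$ be the largest odd integer $\le n$.

| Type | Condition $(*)$ |
|---|---|
| $A_{n-1}$, $n\ge2$ | $\sum_i a_i\min(i,n-i,j)\le j(n-j)/\gcd(j,n)$ for some $1\le j\le n/2$ |
| $B_n$, $n\ge 2$ | $\lambda_1+\dots+\lambda_n\le n/2$ |
| $C_n$, $n\ge3$ | $\lambda_1+\dots+\lambda_m\le m$ |
| $D_n$, $n\ge4$ | $\lambda_1+\dots+\lambda_{n-1}\le m$ (up to triality if $n=4$) |
| $E_6$ | $3a_1+4a_2+6a_3+8a_4+6a_5+3a_6\le10$ |
| $E_7$ | $6a_1+9a_2+12a_3+18a_4+15a_5+10a_6+5a_7\le15$ |
| $E_8$ | $10a_1+15a_2+20a_3+30a_4+24a_5+18a_6+12a_7+6a_8\le15$ |
| $F_4$ | $3a_1+6a_2+4a_3+2a_4\le3$ |
| $G_2$ | $a_1+2a_2\le1$ |

**Main Theorem.** *Let $p$ be any prime. If $(\mathfrak g,V_\lambda)$ occurs in characteristic $p$, then $\lambda$ satisfies $(*)$. The converse holds, except possibly for the four pairs*
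$$(G_2,V_{\omega_1}),\quad(F_4,V_{\omega_4}),\quad(F_4,V_{\omega_1}),\quad(E_8,V_{\omega_2}).$$

Question 0.1 is thus answered completely for all classical algebras and for $E_6$ and $E_7$. Our method does not decide the four pairs above. We also do not treat non-simple monodromy, or the multiplicities of the constituents.

The existence part rests on two results about arbitrary abelian varieties over a finitely generated field of characteristic $p$. Let $V,V_1,\dots,V_r$ be irreducible constituents of their $H^1$.

- A constant twist of $V_1\otimes\dots\otimes V_r$ lies in the $H^1$ of an abelian variety if and only if, at each $p$-adic place, the lengths of the slope intervals of the $V_i$ add up to at most $1$ (Theorem 2.5).
- If at each $p$-adic place the distances of the slopes of $V$ from their median add up to at most $1$, then a constant twist of every $\bigwedge^rV$ lies in the $H^1$ of an abelian variety (Theorem 2.6).

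Both are cases of the expected Honda–Tate theory over function fields. For rank two, see the conjecture of Krishnamoorthy and Pál, and the theorem of Drinfeld recalled with it in [KP].

We now outline the proofs. Necessity comes from an integrality property of the slopes of the crystalline monodromy Lie algebra. It forces the slopes on $V_\lambda$ to be spread over an interval of a certain minimal length, and $(*)$ says that this length is at most $1$.

To form tensor products, we give the abelian varieties multiplication by a large CM field. We then lift them to characteristic zero, up to isogeny, so that their Hodge structures are indefinite at disjoint sets of places. There the tensor product exists, as in Satake's embeddings and van Geemen's half twists [vG], and we reduce it modulo $p$. The freedom to move Hodge types between embeddings that induce the same $p$-adic place is also used in [Bü1], [Bü2] and [XZ].

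Finally we need, for each $\mathfrak g$, a first family whose slopes are as close together as integrality allows. We deform a supersingular abelian variety along an arc in an Iwahori double coset. The monodromy is bounded from above by endomorphisms of a tensor construction, an idea of Bültel [Bü1]. It is bounded from below by a local form of Chai's Hecke symmetry argument [Ch].

Section 1 interprets $(*)$. Section 2 constructs tensor products and exterior powers, and Section 3 proves necessity. Section 4 constructs the first families, and Section 5 proves sufficiency. Section 6 gives examples.

**Conventions.** Cohomology and Dieudonné modules are contravariant, and Frobenius elements are geometric. Fields act on abelian varieties up to isogeny. We use freely the theorems of Dieudonné–Manin, Serre–Tate, Néron–Ogg–Shafarevich and Shimura–Taniyama, and the specialization theorem for Newton polygons [Ka1]. Over a finitely generated field of characteristic $p$, the representation $H^1(A)$ is semisimple, and its Galois-equivariant maps to $H^1(B)$ are spanned by homomorphisms $B\to A$. We call this *Zarhin's theorem* (see [Za], which includes $p=2$).

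**Notations.**

- $k=\overline{\mathbb F}_p$ and $L_0=W(k)[1/p]$, with Frobenius $\sigma$.
- $\overline{\mathbb Q}$ is the algebraic closure of $\mathbb Q$ in $\overline{\mathbb Q}_\ell$.
- $\mathbb D(A)$ is the Dieudonné isocrystal of $A$.
- $\omega_i^\vee$ are the fundamental coweights, and $w_0$ is the longest element of the Weyl group.

## 1. Root System Results

For a rational coweight $\nu$ of $\mathfrak g$, let $w(\lambda,\nu)$ be the difference between the largest and the smallest weight of $\nu$ on $V_\lambda$. As a function of $\nu$ it is convex, even, and invariant under the Weyl group. For dominant $\nu$ it equals $\langle\lambda-w_0\lambda,\nu\rangle$. Hence it is additive in $\lambda$ and linear on the dominant cone.

**Definition 1.1.** An *orbit* is an orbit $O$ of a group of diagram automorphisms on the nodes of the Dynkin diagram. Let $\chi_O$ be the smallest positive multiple of $\sum_{j\in O}\omega_j$ in the root lattice. Let $\nu_O$ be the multiple of $\sum_{j\in O}\omega_j^\vee$ with $\langle\chi_O,\nu_O\rangle=1$. The following orbits are called *preferred*.

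- In type $A_{n-1}$: $\{j\}$ with $j\le n/2$. Here $\nu_O=c\,\omega_j^\vee$ with $c=\gcd(j,n)/(j(n-j))$.
- In type $B_n$: $\{n\}$. Here $\nu_O=(\frac1n,\dots,\frac1n)$.
- In type $C_n$: $\{m\}$. In type $D_n$: $\{n\}$ for odd $n$, and $\{n-1,n\}$ for even $n$. Here the first $m$ coordinates of $\nu_O$ equal $\frac1{2m}$, and the remaining one, if any, is $0$.
- In types $E_6,E_7,E_8,F_4,G_2$: respectively $\{3\},\{5\},\{4\},\{2\},\{2\}$.

**Lemma 1.2.** *Condition $(*)$ says that $w(\lambda,\nu_O)\le1$ for a preferred orbit $O$, up to triality in type $D_4$. It holds as soon as $w(\lambda,\nu_O)\le1$ for some orbit $O$.*

*Proof.* Write $\nu_j=\nu_{\{j\}}$. For some orbits, $\nu_O$ is $t$ times the average of the $\nu_j$, $j\in O$, with $t\ge1$:

- $t=(n-j)/\gcd(j,n)$ for $\{j,n-j\}$, $j<n/2$, in type $A_{n-1}$;
- $t=2$ for $\{1,6\}$ and $t=5/3$ for $\{3,5\}$ in type $E_6$;
- $t=1$ for $\{1,3,4\}$ in type $D_4$.

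By linearity these orbits can be discarded. In type $A_{n-1}$ we then conclude from $w(\omega_i,\omega_j^\vee)=\min(i,n-i,j,n-j)$.

In the other classical types put $S_j=\lambda_1+\dots+\lambda_j$, so that $S_j/j$ is non-increasing. In type $B_n$ we have $w(\lambda,\nu_j)=2S_j/j$, which is smallest for $j=n$. In type $C_n$, the number $w(\lambda,\nu_j)$ is $S_j/j$ for odd $j$, and is $2S_j/j\ge S_{j-1}/(j-1)$ for even $j$. It is smallest for $j=m$.

In type $D_n$ the same formulas hold for $j\le n-2$, and give at least $S_{n-1}/(n-1)$. For odd $n$, the orbits $\{n-1\}$ and $\{n\}$ give $S_{n-1}/n$, while $\{n-1,n\}$ gives $2S_{n-1}/(n-1)$. For even $n$, the orbit $\{n-1,n\}$ gives $S_{n-1}/(n-1)$. The orbits $\{n-1\}$ and $\{n\}$ give $2(S_{n-1}\pm\lambda_n)/n$, which is no smaller, because $|\lambda_n|\le S_{n-1}/(n-1)$ and $n\ge4$. The remaining orbits in $D_4$ are images of these under triality.

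In the exceptional types, let $e_j$ be the order of $\omega_j$ modulo the root lattice. Then
$$w(\omega_i,\nu_j)=\frac{\langle\omega_i-w_0\omega_i,\omega_j^\vee\rangle}{e_j\langle\omega_j,\omega_j^\vee\rangle}.$$
The numbers $\langle\omega_i,\omega_j^\vee\rangle$ are listed in the plates of [Bo]. They show that the preferred $j$ gives the minimum for all $i$ simultaneously, with the values displayed in $(*)$. ∎

## 2. Tensor Products and Exterior Powers

In this section $K$ is a finitely generated field of characteristic $p$.

### First definitions

**Definition 2.1.** A $\overline{\mathbb Q}_\ell$-representation $V$ of the Galois group of $K$ is *abelian* if, over a finite extension of $K$, it embeds in the $H^1$ of an abelian variety. By Frobenius twisting and Weil restriction, the extension can always be taken to be trivial.

Let $V$ be irreducible and abelian, and let $v$ be a $p$-adic place of $\overline{\mathbb Q}$. The *slopes* of $V$ at $v$ are the numbers $s_h=v(\alpha_h)/v(q)$. Here the $\alpha_h$ are the eigenvalues of Frobenius at a closed point, with $q$ elements in its residue field, of a sufficiently small model of $K$. The *width* and the *dispersion* of $V$ are
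$$w_v(V)=\max_h s_h-\min_h s_h,\qquad \delta_v(V)=\min_{t\in\mathbb R}\sum_h|s_h-t|.$$
The minimum is attained at one of the slopes.

A *Weil character* is a character of the Galois group of a finite field whose value at Frobenius is a Weil number of some integral weight, not necessarily an algebraic integer. We regard it as a representation over a finite extension of $K$. It is determined by its weight and its slopes, up to a character of finite order.

Suppose that a number field $E\subset\overline{\mathbb Q}$ acts on $A$. By *the eigenspace* of $A$ we mean the part of $H^1(A)$ on which $E$ acts through this inclusion. For a $p$-adic place $v$ of $E$, put $d_v=[E_v:\mathbb Q_p]$. The $E$-linear characteristic polynomial of Frobenius is the same in $\ell$-adic and crystalline cohomology. So the slopes of the eigenspace above $v$ are those of $A[v^\infty]$ over $\overline K$, with multiplicities divided by $d_v$. With the next lemma, this shows that slopes are well defined.

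**Lemma 2.2.** *Let $V_1,\dots,V_r\subset H^1(A)$ be irreducible, let $\pi$ be a Weil number, and let $N\ge1$. There is a CM field $E\subset\overline{\mathbb Q}$ containing $\pi$ such that:*

1. *$v\ne\bar v$ and $N\mid d_v$ for every $p$-adic place $v$ of $E$;*
2. *each $V_i$ is the eigenspace of an isogeny factor $A_i$ of a power of $A$ on which $E$ acts.*

*Proof.* We have $V_i\subset H^1(A')$ for a simple factor $A'$ of $A$. Let $D=\operatorname{End}^0(A')$. Its centre $Z$ is totally real or CM, and we embed $Z$ in $\overline{\mathbb Q}$ by its action on $V_i$. Choose a CM field $E$ which contains $\pi$, all these centres, and an imaginary quadratic field in which $p$ splits. Enlarge it so that its local degrees are sufficiently divisible at $p$ and at the ramified places of the algebras $D$. Then $D\otimes_ZE$ is a matrix algebra acting on $A'\otimes_ZE$. Let $A_i$ be the image of a primitive idempotent. By Zarhin's theorem its eigenspace is $V_i$. ∎

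### Liftings with prescribed Hodge types

Let $E$ be a CM field with $v\neq\bar v$ for all $v\mid p$. Let $S$ contain one place from each pair $\{v,\bar v\}$. Let $\kappa$ be an algebraically closed field of characteristic $p$, and let $\overline L$ be an algebraic closure of $W(\kappa)[1/p]$. Write $\Sigma_v$ for the set of the $d_v$ embeddings $E\to\overline L$ which induce $v$.

An abelian variety with $E$-action has a polarization whose Rosati involution induces conjugation on $E$ [Ko2, Lemma 9.2]. We only use such polarizations.

**Lemma 2.3.** *Let $A$ be a polarized abelian variety over $\kappa$ with $E$-action. For $v\in S$, let $s_{v,1},\dots,s_{v,n}$ be its slopes at $v$, and let $\Phi_{v,h}\subset\Sigma_v$ be subsets with $\#\Phi_{v,h}=d_vs_{v,h}$. Then there are a finite extension $L$ of $W(\kappa)[1/p]$ and a polarized abelian scheme $\mathcal A$ over $\mathcal O_L$ with $E$-action such that:*

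1. *the special fibre is isogenous to $A$, compatibly with these structures;*
2. *for $\tau\in\Sigma_v$, the $\tau$-part of $H^0(\mathcal A_{\overline L},\Omega^1)$ has dimension $\#\{h:\tau\in\Phi_{v,h}\}$.*

*Proof.* Since $v\ne\bar v$, there is a CM type $\Psi$ with $\Psi\cap\Sigma_v=\Phi_{v,h}$. Let $C_\Psi$ be an abelian scheme of this type over some $\mathcal O_L$, and put $\mathcal G_{v,h}=C_\Psi[v^\infty]$. Its special fibre has rank one over $E_v$ and slope $s_{v,h}$. By the Dieudonné–Manin classification over $E_v$, the special fibre of $\mathcal G_v=\prod_h\mathcal G_{v,h}$ is $E_v$-linearly isogenous to $A[v^\infty]$.

Up to isogeny, the polarization identifies $A[\bar v^\infty]$ with the dual of $A[v^\infty]$. So after an isogeny, $A[p^\infty]$ is the special fibre of $\prod_{v\in S}\mathcal G_v\times\mathcal G_v^\vee$, and the polarization is a multiple of the tautological pairing. The Serre–Tate theorem gives a polarized formal abelian scheme, which is algebraizable. ∎

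**Proposition 2.4.** *Let $A_1,\dots,A_r$ be abelian varieties over $K$ with $E$-action and eigenspaces $V_i$. Let $1\le n_i\le\dim V_i$. For each $A_i$ over $\kappa=\overline K$, choose subsets $\Phi^i_{v,h}$ as in Lemma 2.3. Suppose given integers $c(\tau)$, for $\tau\in\Sigma_v$ and $v\in S$, such that*
$$c(\tau)+\sum_i\#\{h\in J_i:\tau\in\Phi^i_{v,h}\}\in\{0,1\}\tag{1}$$
*for all $\tau$ and all index sets $J_i$ with $\#J_i=n_i$. Then over a finite extension of $K$ there is an abelian variety $B$ with $E$-action whose eigenspace is*
$$\textstyle\bigwedge^{n_1}V_1\otimes\dots\otimes\bigwedge^{n_r}V_r\otimes\chi .$$
*Here $\chi$ is a Weil character of weight $1-\sum n_i$, whose slope at $v\in S$ is the average of $c$ over $\Sigma_v$. Moreover, the projection $\mathfrak m(B\times\prod A_i)\to\mathfrak m(\prod A_i)$ is an isomorphism.*

*Proof.* Let $\mathcal A_i$ be the liftings of Lemma 2.3, and fix an isomorphism $\overline L\cong\mathbb C$. Extend $c$ to all embeddings by $c(\bar\tau)=1-\sum n_i-c(\tau)$. Then $c=\sum n_\Psi1_\Psi$ is an integral combination of indicator functions of CM types. Consider the polarizable rational Hodge structure of weight one
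$$T=\bigotimes_i\textstyle\bigwedge^{n_i}H^1(\mathcal A_{i,\mathbb C},\mathbb Q)\otimes\displaystyle\bigotimes_\Psi H^1(C_{\Psi,\mathbb C},\mathbb Q)^{\otimes n_\Psi},$$
where all operations are over $E$. By (1) and Hodge symmetry, its types are $(1,0)$ and $(0,1)$. Hence $T\cong H^1(\mathcal B,\mathbb Q)$ for an abelian variety $\mathcal B$ with $E$-action. After enlarging $L$, it is defined over $L$.

This isomorphism is a Hodge class on a product of abelian varieties. By Deligne's theorem [De3, 2.9, 2.11], its $\ell$-adic realization is Galois equivariant over a finite extension of any field of definition of these varieties. In particular, after enlarging $L$ again, $\mathcal B$ has good reduction.

Choose a normal, finitely generated $\mathbb Z[1/\ell]$-algebra $R\subset\mathcal O_L$ over which all the abelian schemes and their $E$-actions are defined. Take it so large that the $\ell$-adic isomorphism is equivariant over $\operatorname{Frac}R$. By normality, it is then an isomorphism of lisse sheaves on $\operatorname{Spec}R$. Restrict it to the image of the closed point of $\operatorname{Spec}\mathcal O_L$. The residue field there is a finitely generated subfield of $\overline K$, so it lies in a finite extension of $K$.

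Let $B$ be the fibre of $\mathcal B$ at this point. Over a finite extension of $K$, the representation $H^1(B)$ is given by the displayed formula, applied to the $A_i$ and to the reductions of the $C_\Psi$. These reductions are defined over a finite field. They contribute a Weil character, whose slopes are given by the Shimura–Taniyama formula. Both assertions follow. ∎

### The two theorems

**Theorem 2.5.** *Let $V_1,\dots,V_r\subset H^1(A)$ be irreducible. The following are equivalent.*

1. *$V_1\otimes\dots\otimes V_r\otimes\chi$ is abelian for some Weil character $\chi$.*
2. *$\sum_iw_v(V_i)\le1$ for every $p$-adic place $v$.*

*In that case (1) holds for every $\chi$ for which the product has weight one and slopes in $[0,1]$. The product then lies in $H^1(B)$ for some $B$ with $\mathfrak m(A\times B)\cong\mathfrak m(A)$.*

*Proof.* Statement (1) implies (2), because the slopes of an abelian variety lie in $[0,1]$.

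Assume (2), and take $E$ and the $A_i$ as in Lemma 2.2. For $v\in S$, let $s^i_{v,h}$ be the slopes of $V_i$, and let $s^i_v$ be the smallest one. Let $c_v$ be a rational number such that $t_v=c_v+\sum_is_v^i$ satisfies
$$0\le t_v\le1-\sum_iw_v(V_i).$$
Such numbers exist by (2). If $\chi$ is prescribed, we arrange that its Frobenius value lies in $E$, and take its slopes for the $c_v$. After enlarging $E$, all the $d_vs^i_{v,h}$ and $d_vc_v$ are integers.

Choose pairwise disjoint subsets $P_0,P_1,\dots,P_r$ of $\Sigma_v$ with $\#P_0=d_vt_v$ and $\#P_i=d_vw_v(V_i)$. Since $s_v^i+w_v(V_i)\le1$, we can choose $Q_i\subset\Sigma_v\setminus P_i$ with $\#Q_i=d_vs_v^i$. Let $\Phi^i_{v,h}$ be the union of $Q_i$ and a subset of $P_i$ with $d_v(s^i_{v,h}-s_v^i)$ elements. Put $c=1_{P_0}-\sum_i1_{Q_i}$ on $\Sigma_v$.

The $P_i$ are disjoint, so condition (1) of Proposition 2.4 holds with all $n_i=1$. The average of $c$ is $c_v$. Proposition 2.4 gives $B$ and a Weil character with slopes $c_v$. If $\chi$ was prescribed, the two characters agree over a finite extension. ∎

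**Theorem 2.6.** *Let $V\subset H^1(A)$ be irreducible, with $\delta_v(V)\le1$ for every $p$-adic place $v$. For each $r$ there is a Weil character $\chi$ such that $\bigwedge^rV\otimes\chi$ lies in $H^1(B)$ for some $B$ with $\mathfrak m(A\times B)\cong\mathfrak m(A)$.*

*Proof.* Take $E$ as in Lemma 2.2, with all $d_vs_{v,h}$ integral. For $v\in S$, let $s_{v,e}$ be a slope at which the minimum defining $\delta_v(V)$ is attained. Write $\delta_v(V)=\delta_v^-+\delta_v^+$ for the contributions of the smaller and of the larger slopes.

Apply the preceding proof to the single representation $V$, with $c_v=\delta^-_v-s_{v,e}$. This is allowed, since the shifted slopes lie in $[0,\delta_v(V)]$. So after a twist we may assume that $s_{v,e}=\delta_v^-$.

Choose $\Phi\subset\Sigma_v$ with $\#\Phi=d_v\delta_v^-$. For the slopes smaller than $s_{v,e}$, obtain the $\Phi_{v,h}$ by removing pairwise disjoint subsets from $\Phi$. For the others, add pairwise disjoint subsets of $\Sigma_v\setminus\Phi$. There is enough room because $\delta_v^-+\delta^+_v\le1$.

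For each $\tau$, the number $1_{\Phi_{v,h}}(\tau)$ is the same for all $h$ with at most one exception. Hence $\#\{h\in J:\tau\in\Phi_{v,h}\}$, for $\#J=r$, takes at most two values, and these are consecutive. Let $-c(\tau)$ be the smaller one, and apply Proposition 2.4. ∎

## 3. The Main Theorem: Necessity

**Lemma 3.1.** *Let $(\mathfrak h,\varphi)$ be an isocrystal over $k$ with a $\varphi$-equivariant Lie bracket, such that $\mathfrak h$ is absolutely simple. Let $\nu$ be the dominant rational coweight defined by the slope grading. If $\nu\ne0$, there is an orbit $O$ such that $w(\lambda,\nu_O)\le w(\lambda,\nu)$ for all $\lambda$.*

*Proof.* Let $G$ be the pinned split adjoint group over $\mathbb Q_p$ of the type of $\mathfrak h$, so that $\operatorname{Aut}(\operatorname{Lie}G)=G\rtimes\mathrm{Out}$. The torsor $\mathcal T=\operatorname{Isom}(\operatorname{Lie}G_{L_0},\mathfrak h)$ carries a Frobenius structure.

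The coordinate ring of $\mathcal T/G$ is an isocrystal of slope zero, hence of the form $R\otimes L_0$ for an étale $\mathbb Q_p$-algebra $R$. Let $R_0$ be a field factor of $R$, with stabilizer $\Delta\subset\mathrm{Out}$. The part $\mathcal T_0$ of $\mathcal T$ over $R_0$ is a $\varphi$-stable torsor under $G\rtimes\Delta$. It turns representations of $G\rtimes\Delta$ into isocrystals.

A geometric point of $\mathcal T_0$ identifies the slope grading with a rational cocharacter of $G$. Its dominant conjugate depends only on the image of the point in $\operatorname{Spec}(R_0\otimes L_0)$. It is unchanged by $\varphi$ and by the Galois group of $L_0$, which together act transitively on these images. Hence $\nu$ is fixed by $\Delta$.

Choose a $\Delta$-orbit $O$ of simple roots on which $\nu$ is positive. The representation $V_{\chi_O}$ of $G$ extends to $G\rtimes\Delta$. Each of its other weights is obtained from $\chi_O$ by subtracting simple roots, at least one of them in $O$. So the largest slope $\langle\chi_O,\nu\rangle$ of the associated isocrystal has multiplicity one. By Dieudonné–Manin it is an integer $N$, and $N\ge1$.

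Average $\nu$ over the group generated by the simple reflections outside $O$. The result is $\Delta$-invariant and is killed by the simple roots outside $O$. Its pairing with $\chi_O$ is $N$. It therefore equals $N\nu_O$, and convexity gives $w(\lambda,\nu)\ge Nw(\lambda,\nu_O)$. ∎

We use the following results of Pál [Pá] and D'Addezio [DA]. Let $A$ be an abelian scheme over a smooth curve over a finite field. Its overconvergent Dieudonné isocrystal is semisimple. The arithmetic monodromy groups of this isocrystal and of the $\ell$-adic sheaf $H^1$ have the same group of components. Their neutral components, together with their tautological representations, are isomorphic over an algebraically closed field.

**Proposition 3.2.** *If $(\mathfrak g,V_\lambda)$ occurs in characteristic $p$, then $\lambda$ satisfies $(*)$.*

*Proof.* Let $A$, defined over a finitely generated field, realize the pair. Its arithmetic $\ell$-adic monodromy group $G_\ell$ is reductive, and its derived Lie algebra is $\mathfrak m(A)$. By Hilbert irreducibility we may specialize to a curve over a finite field without changing $G_\ell$. After passing to a finite cover and to a simple factor, we may assume that $G_\ell$ is connected and $A$ is simple.

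For a closed point $x$, let $G_x\subset\mathrm{GL}(\mathbb D(A_{x,k}))$ be the crystalline arithmetic monodromy group. It is connected, and its derived Lie algebra $\mathfrak h_x$ is a form of $\mathfrak g$. The Frobenius $\varphi$ normalizes $G_x$, because Frobenius pullback permutes the subobjects of the tensor constructions which define $G_x$. So $\mathfrak h_x$ is a subisocrystal of $\operatorname{End}\mathbb D(A_{x,k})$. The slope cocharacter $\nu_x$ factors through $G_x$, since $G_x$ contains the Frobenius endomorphism $\pi_x$.

We claim that some $\nu_x$ is not central. By Zarhin's theorem and a comparison of dimensions, the commutant of $G_x$ is $\operatorname{End}^0(A)\otimes L_0$. Let $Z$ be the centre of $\operatorname{End}^0(A)$. If $\nu_x$ is central, it is scalar on each eigenspace of $Z$. The ratios of the roots of the $Z$-linear characteristic polynomial of $\pi_x$ are then units at all places above $p$. They are also units at the other finite places and have absolute value $1$. So they are roots of unity, of order bounded in terms of $\dim A$.

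If this held for all $x$, a fixed power of every $\pi_x$ would lie in $Z$. By Chebotarev's theorem the connected group $G_\ell$ would be commutative. This proves the claim.

Choose $x$ with $\nu_x$ not central. The $\mathfrak h_x$-module $\mathbb D(A_{x,k})$ has $V_\lambda$ as a geometric constituent, and its slopes lie in $[0,1]$. Hence $w(\lambda,\nu_x)\le1$. Now apply Lemmas 3.1 and 1.2. ∎

## 4. Families with Prescribed Monodromy

In this section $\mathfrak g$ is of type $A$, $B$, $C$, $D$ or $E$. We fix a preferred orbit $O$ and put $\nu=\nu_O$.

The *basic representations* of $\mathfrak g$ are the following:

- the standard representation, in types $A$, $B$, $C$;
- the standard and the two half-spin representations, in type $D$;
- $V_{\omega_1}$, $V_{\omega_7}$, $V_{\omega_8}$, in types $E_6$, $E_7$, $E_8$ respectively.

The weights of $\nu$ on these lie in $[-\frac12,\frac12]$. In types $D$ and $E$ they lie in $[-\frac14,\frac14]$: the largest absolute values are $\frac14,\frac16,\frac16,\frac15$ for $D_n,E_6,E_7,E_8$.

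### An arc through a supersingular point

Let $\mathfrak S=W(k)[[u]]$, with $\sigma(u)=u^p$.

**Construction 4.1.** Let $G$ be the unramified adjoint group over $\mathbb Q_p$ of the type of $\mathfrak g$ which is split, except in type $D_n$ with $n$ even, where Frobenius exchanges the nodes $n-1$ and $n$. Let $M$ be the standard Levi subgroup whose simple roots are those outside $O$. Its rational characters are generated by $\chi_O$, which is primitive in the root lattice. By Kottwitz's classification of the basic classes of $M$ [Ko1], some $b\in G(L_0)$ has Newton point $\nu$.

Let $\mathcal I$ be a $\sigma$-stable Iwahori subgroup. By a theorem of He [He1, §3], [He2], the $\sigma$-conjugacy class of $b$ contains a $\sigma$-straight element $y$ of the Iwahori–Weyl group. This means that $(y\sigma)^j$ has $j$ times the length of $y$, for all $j\ge1$. Consequently $(\mathcal Iy\sigma\mathcal I)^j=\mathcal I(y\sigma)^j\mathcal I$. So all elements of $\mathcal Iy\mathcal I$, over any algebraically closed residue field, have Newton point $\nu$.

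Write $y=s_1\cdots s_r\tau$ as a reduced product of simple affine reflections and an element $\tau$ of length zero. Let $x_i(u)$ parametrize the root subgroup of $G^{\rm sc}$ for the negative of the affine root of $s_i$. Then $x_i(0)=1$, and $x_i(u)\in\mathcal Is_i\mathcal I$ when $u$ is a unit.

Let $I_p$ be the inner form of $G^{\rm sc}$ with Frobenius $\operatorname{Ad}(\tau)\sigma$, and put
$$\beta(u)=x_1(u)\cdots x_r(u)\in I_p(\mathfrak S[1/p]).$$
Then $\beta(0)=1$, and the generic Newton point of $\beta$ is $\nu$.

**Construction 4.2.** Take the quasi-split form of $\mathfrak g$ over $\mathbb Q$ with the following splitting field:

- an imaginary quadratic field in which $p$ splits, if $w_0\ne-1$;
- a real quadratic field in which $p$ is inert, exchanging the nodes $n-1$ and $n$, in type $D_n$ with $n$ even;
- $\mathbb Q$, otherwise.

Inner forms can be prescribed at finitely many places [BH]. So there is a simply connected inner form $I$ over $\mathbb Q$ with $I(\mathbb R)$ compact and $I_{\mathbb Q_p}\cong I_p$. The Galois conjugates of $\nu$ are $\nu$ and $-w_0\nu$.

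Let $Y$ be a rational representation of $I$ whose geometric constituents are the basic representations and their Galois conjugates. Let $\mathcal E$ be a supersingular elliptic curve over $k$, and put $A_0=\mathcal E\otimes Y$, an abelian variety up to isogeny. The group $I$ acts on $A_0$. It preserves the polarization given by an invariant positive definite form on $Y$.

For an isocrystal $(N_0,\varphi_0)$ over $k$ with an action of $I_{\mathbb Q_p}$, let $N_0^\beta$ be the module $N_0\otimes\mathfrak S[1/p]$ with Frobenius $\beta(u)(\varphi_0\otimes\sigma)$. This construction is functorial, and is compatible with tensor products and duals.

We note that a Frobenius-equivariant map $f$ between $F$-isocrystals over $\mathfrak S[1/p]$ is horizontal. Indeed, $\nabla f$ is fixed by Frobenius, and is therefore divisible by every power of $u$.

**Lemma 4.3.** *After replacing $\beta(u)$ by $\beta(u^{p^a})$ for some $a$, there is a polarized abelian scheme $A$ over $k[[u]]$ whose special fibre is isogenous to $A_0$, compatibly with the polarization, and such that $\mathbb D(A)=\mathbb D(A_0)^\beta$.*

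*Proof.* The first step follows [Ka1, 2.6]. Let $N=\mathbb D(A_0)^\beta$. Its generic slopes are $\frac12$ plus the weights of $\nu$ on $Y$, so they lie in $[0,1]$. Over the Witt ring of the perfection of $k((u))$, there is therefore a lattice stable under $\varphi$ and $p\varphi^{-1}$.

That Witt ring is the $p$-adic completion of the union of the rings $\mathcal O[u^{1/p^a}]$, where $\mathcal O$ is the $p$-adic completion of $\mathfrak S[1/u]$. So after a substitution $u\mapsto u^{p^a}$, the lattice comes from a lattice $\Lambda'$ over $\mathcal O$. The module $\Lambda=N\cap\Lambda'$ is finitely generated and reflexive over $\mathfrak S$, hence free, and it spans $\Lambda'$. The matrix $F$ of $\varphi$ on $\Lambda$ and the matrix $F'=pF^{-1}$ have entries in $\mathfrak S[1/p]\cap\mathcal O=\mathfrak S$.

After one more substitution $u\mapsto u^p$, the matrix $dF/du$ is divisible by $p$. A connection $d+\Theta\,du/u$ makes $\varphi$ horizontal if and only if
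$$\Theta=F\sigma(\Theta)F'-\frac up\frac{dF}{du}F'.$$
By iteration, this equation has a solution with entries in $u\mathfrak S$. Thus $\Lambda$ is a Dieudonné crystal.

Over $k[[u]]$ the Dieudonné functor is an equivalence [dJ, Main Theorem 1], so $\Lambda$ comes from a $p$-divisible group. The polarization pairing on $\mathbb D(A_0)$ is $I$-invariant, so it extends to $N$. The Serre–Tate theorem and algebraization give $A$. ∎

### A symmetric deformation space

**Lemma 4.4.** *There are a complete noetherian local $k$-algebra $R$ with residue field $k$, a polarized abelian scheme $\mathcal A$ over $R$ with supersingular closed fibre $\mathcal A_x$, an action of $I$ on $\mathcal A_x$ preserving the polarization, and an arc $z:\operatorname{Spec}k[[u']]\to\operatorname{Spec}R$, with the following properties.*

1. *Over a finite extension $k[[u']]$ of $k[[u]]$, the abelian scheme $A$ is an isogeny factor of $\mathcal A_z$, equivariantly for $I$ on the closed fibre.*
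2. *The commutant $\mathcal C$ of $I$ in $\operatorname{End}^0(\mathcal A_x)$ lifts to $\mathcal A_z$.*
3. *A Zariski dense subgroup $\Gamma\subset I(\mathbb Q)$ acts on $R$, and each $\gamma\in\Gamma$ lifts to a prime-to-$p$ quasi-isogeny between $\mathcal A$ and $\gamma^*\mathcal A$.*
4. *If $\mathcal C$ lifts to $\mathcal A$ over an integral closed subscheme of $\operatorname{Spec}R$ with function field $\Omega$, then $\mathfrak m(\mathcal A_\Omega)\subset\operatorname{Lie}I_{\overline{\mathbb Q}_\ell}$.*

In (4) we identify $H^1(\mathcal A_\Omega)$ with $H^1(\mathcal A_x)$, which is possible because $R$ is strictly henselian.

*Proof.* We start with a remark on (4). As $\mathcal A_x$ is supersingular, $\mathcal C\otimes\overline{\mathbb Q}_\ell$ is the whole commutant of $I$ on $H^1(\mathcal A_x)$. So each $X\in\mathfrak m(\mathcal A_\Omega)$ preserves every irreducible $I$-submodule $U$. It acts there by an operator $X_U$ which depends only on the isomorphism class of $U$.

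**Types $A$, $B$, $C$.** Let $R$ be the universal deformation ring in characteristic $p$ of the polarized special fibre of $A$, and let $z$ be given by $A$. An element of $\mathcal C$ extends to $\mathbb D(A_0)^\beta$. By [dJ] and Serre–Tate, a multiple of it lifts to $A$. This gives (2).

Let $\Gamma$ consist of the elements of $I(\mathbb Q)$ which are automorphisms of $\mathcal A_x[p^\infty]$. It is Zariski dense by weak approximation, and (3) follows from Serre–Tate.

For (4), let $U$ be the standard representation. The polarization pairs a copy of $U$ perfectly with a copy of $U^\vee$, so $X_{U^\vee}=-{}^tX_U$. In types $B$ and $C$ this says that $X_U$ preserves the invariant form. In type $A$, the operator $X_U$ has trace zero, because the monodromy is semisimple. In both cases $X\in\operatorname{Lie}I$.

**Types $D$ and $E$.** We need the following facts on a Shimura variety of Hodge type for a group $J$, with hyperspecial level at $p$ and small level away from $p$.

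- It has a smooth integral model $\mathcal S$, finite over a Siegel moduli scheme. The prime-to-$p$ Hecke action on the tower of these models is compatible with that on the Siegel tower. Each $J$-invariant tensor has an $\ell$-adic realization on $\mathcal S$, and a realization in $F$-isocrystals on the special fibre [Ki], [KM], [KMS].
- For $x\in\mathcal S(k)$, let $J_x$ be the $\mathbb Q$-group of self-quasi-isogenies of the abelian variety at $x$ which fix these tensors. Then $J_x\otimes\mathbb Q_\ell$ is the centralizer in $J_{\mathbb Q_\ell}$ of a sufficiently divisible power of Frobenius [KMS, §6].

*The Shimura variety.* The slopes $s_h$ of $A$ over $\kappa=\overline{k((u))}$ lie in $[\frac14,\frac34]$. Choose $d$ divisible by $4$ such that all $ds_h$ are integers. Choose a CM field $E$ of degree $2d$, unramified at $p$, with exactly two places $v\neq\bar v$ above $p$. Divide $\Sigma_v$ into four parts $P_1,P_2,Q_1,Q_2$ of equal size. Let $C$ be a CM abelian scheme whose type meets $\Sigma_v$ in $Q=Q_1\cup Q_2$. Its reduction is supersingular.

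For $i=1,2$, form $\Phi^i_{v,h}$ by adding a subset of $P_i$ to $Q$ if $s_h\ge\frac12$, and by removing a subset of $Q_i$ from $Q$ otherwise. Lemma 2.3 gives two liftings of $A_\kappa\otimes E$. Let $M_1,M_2$ be their rational Hodge structures, and let $M_0$ be that of $C$.

At each embedding of $E$, one of $M_1,M_2$ has only the Hodge type of $M_0$. Hence
$$T=M_1\otimes_EM_2\otimes_EM_0^{-1}$$
has types $(1,0)$ and $(0,1)$. It is polarized as a direct summand of $M_1\otimes_{\mathbb Q}M_2\otimes_{\mathbb Q}M_0^\vee$.

Let $J$ be the group of triples of $E$-linear similitudes of $M_0,M_1,M_2$ with a common multiplier in $\mathbb G_m$. It is unramified at $p$. The unitary groups of $M_1$ and $M_2$ are indefinite at some real place, since the $s_h$ are not all equal. The action of $J$ on $M_0\oplus M_1\oplus M_2\oplus T$ defines a Shimura datum of Hodge type.

Let $\mathcal A$ be the universal abelian scheme on $\mathcal S$. Up to isogeny it is a product of four factors with $E$-action. The tautological isomorphism
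$$\theta:T\otimes_EM_0\cong M_1\otimes_EM_2$$
is $J$-invariant, so it has $\ell$-adic and crystalline realizations.

*The arc.* Our liftings define a point of the Shimura variety over a finite extension $L$ of $W(\kappa)[1/p]$. Its first three factors have good reduction, and by $\theta$ so has the fourth. Since $\mathcal S$ is finite over the Siegel scheme, the point extends to $\mathcal O_L$.

Its reduction is defined over a finite extension $k((u'))$ of $k((u))$. There $\mathcal A$ is isogenous to $C_k\times(A\otimes E)^2\times B$ for some $B$. By the same argument, this point extends to an arc $z$ over $k[[u']]$. Let $x$ be its closed point, and let $R$ be the completed local ring of $\mathcal S_k$ at $x$.

The first three factors of $\mathcal A_x$ are supersingular, and by $\theta$ so is the fourth. Hence $J_x\otimes\mathbb Q_\ell=J_{\mathbb Q_\ell}$. It follows that $J_x$ projects isomorphically onto the group of triples of $E$-linear similitudes of $C_k$, $A_0\otimes E$, $A_0\otimes E$ with a common multiplier. So $\gamma\mapsto(1,\gamma,\gamma)$ defines a homomorphism $I\to J_x$. This gives (1).

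*Proof of (2).* By $\theta$, the $F$-isocrystal $\mathbb D(\mathcal A_z)$ is the pullback of an $F$-isocrystal over $k[[u]]$, built from $\mathbb D(A)$ and $\mathbb D(C_k)$ by sums, tensor products and duals. Since $J_x$ fixes $\theta$, the underlying Frobenius module is $\mathbb D(\mathcal A_x)^\beta$. Every element of $\mathcal C$ extends to it, and we conclude as in the first case.

*Proof of (3).* Choose a point $\tilde x$ above $x$ at infinite prime-to-$p$ level. Its level structure gives a homomorphism $I(\mathbb Q)\to J(\mathbb A_f^p)$. The elements of $I(\mathbb Q)$ which are automorphisms of $\mathcal A_x[p^\infty]$ fix the image of $\tilde x$ in the Siegel tower. So they permute the fibre over this image. That fibre is finite, because it injects into the corresponding fibre at finite level. A subgroup $\Gamma$ of finite index therefore fixes $\tilde x$, and its Hecke action on $R$ is as required.

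*Proof of (4).* Let $U,U'$ be irreducible constituents of $H^1(A_0)$. The monodromy acts trivially on $H^1(C_k)$. By $\theta$, the module $U\otimes U'$ is a summand of $H^1(\mathcal A_x)$, on which $X$ acts as $X_U\otimes1+1\otimes X_{U'}$.

This operator commutes with all $I$-endomorphisms. In particular it commutes with $\sum_ae_a\otimes e^a$, where $(e_a)$ and $(e^a)$ are dual bases of $\operatorname{Lie}I$ for the Killing form. Thus
$$\sum_a[X_U,e_a]\otimes e^a+\sum_ae_a\otimes[X_{U'},e^a]=0 .$$
Reducing the first tensor factor modulo $\operatorname{Lie}I$, we see that $X_U$ normalizes $\operatorname{Lie}I$. So $X_U=\xi_U+\text{scalar}$ for some $\xi_U\in\operatorname{Lie}I$, and likewise for $U'$. The scalars vanish, since the monodromy acts with trace zero.

The equation now reads $\sum_a[\xi_U-\xi_{U'},e_a]\otimes e^a=0$, so $\xi_U=\xi_{U'}$. Hence $X$ acts on the first three factors as a single element of $\operatorname{Lie}I$. By $\theta$, the same holds on the fourth. ∎

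### The monodromy

**Proposition 4.5.** *There is an abelian variety $A'$ over a finitely generated field of characteristic $p$ with $\mathfrak m(A')\cong\mathfrak g$ and the following property. Each basic representation $U$ underlies a Galois subrepresentation of $H^1(A')$, whose slopes at any $p$-adic place are $\frac12$ plus the weights on $U$ of $\nu$ or of $-w_0\nu$.*

*Proof.* We use Lemma 4.4. Let $Z\subset\operatorname{Spec}R$ be the reduced closed subscheme defined by two conditions:

- the order $\mathcal C\cap\operatorname{End}(\mathcal A_z)$ lifts;
- the Newton polygon lies on or above the generic Newton polygon of $\mathcal A_z$.

Both conditions depend only on the $p$-divisible group, and $\Gamma$ commutes with $\mathcal C$. So $Z$ is stable under $\Gamma$.

Let $Z_1$ be an irreducible component of $Z$ containing the arc $z$, with function field $\Omega$. Its stabilizer $\Gamma_1$ has finite index in $\Gamma$, so it is Zariski dense in $I$. An element $\gamma\in\Gamma_1$ acts on $\Omega$, and $\gamma^*\mathcal A_\Omega$ is isogenous to $\mathcal A_\Omega$ by a map which induces $\gamma$ on $H^1(\mathcal A_x)$. Monodromy is preserved by isogenies and by isomorphisms of base fields. Hence $\gamma$ normalizes $\mathfrak m(\mathcal A_\Omega)$. By Lemma 4.4(4), $\mathfrak m(\mathcal A_\Omega)$ is an ideal of $\operatorname{Lie}I_{\overline{\mathbb Q}_\ell}\cong\mathfrak g$.

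If this ideal were zero, $\mathcal A_\Omega$ would be geometrically isogenous to an abelian variety over $k$, by Zarhin's theorem. The Newton polygon would then be constant on $Z_1$. But $\mathcal A_x$ is supersingular and the generic fibre of $\mathcal A_z$ is not. Hence $\mathfrak m(\mathcal A_\Omega)\cong\mathfrak g$.

Let $A'$ be a model of $\mathcal A_\Omega$, with its $\mathcal C$-action, over a finitely generated field. The Galois group commutes with $\mathcal C$, so it preserves each irreducible $I$-submodule of $H^1(A')$.

The central idempotents of $\mathcal C\otimes\mathbb Q_p$ decompose the $p$-divisible group over $Z_1$ up to isogeny. The total Newton polygon is the same at the generic points of $Z_1$ and of $z$. The polygon of each summand can only rise under specialization, so it too is the same at both points.

The slopes of $U$ at $v$ are therefore those of the corresponding isotypic part of $\mathbb D(\mathcal A_x)^\beta$. These are $\frac12$ plus the weights on $U$ of a Galois conjugate of $\nu$. ∎

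## 5. The Main Theorem: Sufficiency

We keep the notation of Section 4. Call a dominant weight $\mu$ *realized* if there is an abelian variety $B$ such that $\mathfrak m(A'\times B)\to\mathfrak m(A')=\mathfrak g$ is an isomorphism and $V_\mu$ is a constituent of $H^1(B)$.

We always work over a finitely generated field over which the arithmetic monodromy groups are connected. Irreducible Galois constituents are then irreducible under $\mathfrak g$.

**Lemma 5.1.** *Let $B$ be as above, and let $V\subset H^1(B)$ be an irreducible Galois constituent of highest weight $\mu$. Then $w_v(V)=w(\mu,\nu)$ for all $v$.*

*Proof.* Choose a closed point of a model at which all slopes of $A'\times B$ are generic. Its Frobenius lies in a maximal torus of the arithmetic monodromy group. The normalized $v$-adic valuations of the roots on this element define a rational coweight $\nu'$ of $\mathfrak g$, which we may take to be dominant. The slopes of any irreducible constituent are the weights of $\nu'$ plus a constant. Thus $w_v(V)=w(\mu,\nu')$.

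It suffices to show that $\nu'\in\{\nu,-w_0\nu\}$. Let $U$ be the standard representation, or the basic representation in type $E$. By Proposition 4.5, after possibly replacing $\nu'$ by $-w_0\nu'$, the coweights $\nu'$ and $\nu$ have the same weights on $U$.

In types $A$, $B$, $C$ this gives $\nu'=\nu$. In type $D_n$ it determines $\nu'$ up to the sign of its last coordinate. For even $n$ that coordinate is zero, and for odd $n$ the sign change is $-w_0$.

In types $E_6,E_7,E_8$, the coweight $\nu$ is a multiple of $\omega_j^\vee$, where $\omega_j$ is the highest weight of $\bigwedge^2U$, $\bigwedge^3U$, $\bigwedge^5U$ respectively. So $\langle\omega_j,\nu'\rangle=\langle\omega_j,\nu\rangle$. Moreover $\nu'$ and $\nu$ have the same length for the trace form of $U$. The equality case of the Cauchy–Schwarz inequality gives $\nu'=\nu$. ∎

Write $w(\mu)=w(\mu,\nu)$. Lemma 5.1 and Theorem 2.5 give the following.

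**Corollary 5.2.** *If $\mu_1,\dots,\mu_r$ are realized and $\sum w(\mu_i)\le1$, then the highest weight of every constituent of $V_{\mu_1}\otimes\dots\otimes V_{\mu_r}$ is realized.* ∎

**Theorem 5.3 (The Main Theorem).** *A pair $(\mathfrak g,V_\lambda)$ which occurs in characteristic $p$ satisfies $(*)$. Conversely, a pair which satisfies $(*)$ occurs in every characteristic $p>0$, unless possibly it is $(G_2,V_{\omega_1})$, $(F_4,V_{\omega_4})$, $(F_4,V_{\omega_1})$ or $(E_8,V_{\omega_2})$.*

*Proof.* The first statement is Proposition 3.2.

For the second, note that the excluded pairs include all solutions of $(*)$ in types $F_4$ and $G_2$. In the other types, Lemma 1.2 gives a preferred orbit with $w(\lambda)\le1$, after applying triality if necessary. The basic representations and their duals are realized by $A'$ itself. Let $U$ be as in the proof of Lemma 5.1.

*Type $B_n$.* If the $\lambda_i$ are integers with sum $N$, then $V_\lambda\subset U^{\otimes N}$ and $Nw(\omega_1)=2N/n\le1$. So $\lambda$ is realized.

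Otherwise all $\lambda_i\ge\frac12$, and $(*)$ forces $V_\lambda$ to be the spin representation. Take the Kuga–Satake abelian scheme on a Shimura variety for $\mathrm{GSpin}(2n-1,2)$ with hyperspecial level at $p$. In characteristic zero its monodromy is $\mathfrak{so}_{2n+1}$, acting by a multiple of the spin representation. The geometric connected components of the generic and special fibres correspond bijectively at every prime-to-$p$ level [MP]. So the monodromy in characteristic $p$ is the same.

In the remaining types we use that $V_\lambda\subset\bigotimes V_{\omega_i}^{\otimes a_i}$ and that $w$ is additive. By Corollary 5.2, it suffices to realize each $\omega_i$ with $w(\omega_i)\le1$.

*Type $A_{n-1}$.* Here $w(\omega_i)=c\min(i,n-i,j)$. If the minimum is $i$ or $n-i$, apply Corollary 5.2 to $U^{\otimes i}$ or to $(U^\vee)^{\otimes(n-i)}$. Otherwise $cj\le1$. At each place, $U$ has two slopes at distance $c$, with multiplicities $j$ and $n-j$. So $\delta_v(U)=cj$, and Theorem 2.6 realizes $\bigwedge^iU$.

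*Type $C_n$.* Here $\delta_v(U)=2m\cdot\frac1{2m}=1$, and $V_{\omega_i}\subset\bigwedge^iU$. Apply Theorem 2.6.

*Type $D_n$.* The half-spin representations are basic. For $i\le n-2$ we have $V_{\omega_i}\subset U^{\otimes i}$ and $w(\omega_i)=i\,w(\omega_1)$.

*Type $E$.* Write $V_i=V_{\omega_i}$. Apply Corollary 5.2 successively to the following inclusions. The sum of the widths of the factors is in brackets.

- $E_6$: $V_3\subset V_1^{\otimes2}$, $V_5\subset V_6^{\otimes2}$ and $V_2\subset V_1\otimes V_6$ $[\frac6{10}]$; then $V_4\subset V_1^{\otimes3}$ $[\frac9{10}]$.
- $E_7$: $V_1,V_6\subset V_7^{\otimes2}$ $[\frac{10}{15}]$; $V_2\subset V_1\otimes V_7$ $[\frac{11}{15}]$; $V_3\subset V_1^{\otimes2}$ $[\frac{12}{15}]$; $V_5\subset V_7^{\otimes3}$ $[\frac{15}{15}]$.
- $E_8$: $V_1,V_7\subset V_8^{\otimes2}$ $[\frac{12}{15}]$.

The only fundamental weight of width at most $1$ which is not reached is $\omega_2$ in type $E_8$. Its width is exactly $1$, so it is needed only for $\lambda=\omega_2$. ∎

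## 6. Examples

**Example 6.1.** For $\mathfrak{sl}_2$ only the standard representation occurs, as in characteristic zero. For $\mathfrak{sl}_3$ the representations which occur are those of dimensions $3$, $6$ and $8$. For odd $n\ge3$, the pair $(\mathfrak{sl}_n,\operatorname{Sym}^r)$ occurs if and only if $r\le(n^2-1)/4$. For odd $n$, the pair $(\mathfrak{sp}_{2n},\operatorname{Sym}^r)$ occurs if and only if $r\le n$.

**Example 6.2.** Let $A$ be any abelian threefold with slopes $\frac13$ and $\frac23$ over a finitely generated field $K$ of characteristic $p$. Every constituent of $H^1(A)$ has width at most $\frac13$. By Theorem 2.5, the representation $H^1(A)^{\otimes3}(1)$, and hence $H^3(A)(1)$, embeds in the $H^1$ of an abelian variety over $K$.

**Example 6.3.** In every characteristic $p>0$ there are abelian varieties with monodromy $E_6$, $E_7$ and $E_8$. For $E_7$ exactly thirteen nontrivial irreducible representations occur. For $E_8$ the representations of dimensions $248$, $3875$, $27000$ and $30380$ occur. The one of dimension $147250$ is not decided here, and no other nontrivial one occurs.
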